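\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\newcommand{\WFa}{\WF_{\rm a}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\numberwithin{equation}{section}

\title{Analytic hypoellipticity and stability of radial points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a differential operator with analytic coefficients and real principal symbol, and let $\rho_0$ be a simple characteristic point. We show that smoothness of $u$ and analyticity of $Pu$ at $\rho_0$ force analyticity of $u$ at $\rho_0$ \emph{if and only if} $\rho_0$ is a Lyapunov stable radial point. For operators of mixed type, $P=b(x)D_{x_1}^2+a(x)D_{x_1}+Q(x,D_{x'})$, with $b(0)=0$, $db(0)\neq0$ and $Q$ positive elliptic, smooth solutions are analytic near $0$ exactly when $b(0,x')\geq0$ for small $x'$. We also prove the theorem of Galkowski--Zworski on radial Lagrangians without assuming that the principal symbol is real.
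\end{abstract}

\maketitle

\section{Introduction}

The operators of Keldysh and Tricomi,
\[
x_1D_{x_1}^2+D_{x_2}^2\qquad\text{and}\qquad x_2D_{x_1}^2+D_{x_2}^2,
\]
both change type across a line. Smooth solutions of the first are analytic near that line, while those of the second need not be. We determine the exact boundary between these two kinds of behaviour.

Analyticity for the Keldysh operators arising in Vasy's approach to resonances \cite{Va} was conjectured by Zworski \cite{Zw}. Lebeau--Zworski \cite{LZ} treated a model case and Zuily \cite{Zu} the general one, both with a restriction on lower order terms. Galkowski--Zworski \cite{GZ} removed the restriction. They deduced their result from a microlocal theorem for real principal symbols whose Hamilton field is radial on a Lagrangian. Petersen--Vasy \cite{PV} applied that theorem to Killing horizons, and analytic radial estimates in other settings are due to Guedes Bonthonneau--Guillarmou--J\'ez\'equel \cite{GGJ} and J\'ez\'equel \cite{J}. These works give sufficient conditions for analyticity. The following condition is also necessary.

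\begin{theo}\label{t:1}
Let $U\subset\RR^n$ be a neighbourhood of $0$ and let
\begin{equation}\label{eq:mixed}
P=b(x)D_{x_1}^2+a(x)D_{x_1}+Q(x,D_{x'}),\qquad x=(x_1,x'),
\end{equation}
have analytic coefficients in $U$. Assume that $b$ is real, $b(0)=0$, $db(0)\neq0$, and that $Q$ is of order two with a positive definite principal symbol $q(x,\xi')$.
\begin{enumerate}
\item[(i)] If $b(0,x')\geq0$ for all small $x'$, there is a neighbourhood $U'$ of $0$ such that
\[
u\in C^\infty(U),\ \ Pu\in C^\omega(U)\ \Longrightarrow\ u\in C^\omega(U').
\]
\item[(ii)] Otherwise there is $u\in C^\infty(U)$ such that $Pu$ is analytic near $0$, but $u$ belongs to no Gevrey class in any neighbourhood of $0$.
\end{enumerate}
\end{theo}

\noindent{\bf Remarks:} 1. The case $b=\pm x_1$ is \cite[Theorem 1]{GZ}. It lies on the boundary of the class in (i): the conclusion holds for $b=x_1+k|x'|^2$ when $k\geq0$ and fails for every $k<0$.

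\noindent 2. The assumption $db(0)\neq0$ cannot be omitted, as the Baouendi--Goulaouic operator $x_2^2D_{x_1}^2+D_{x_2}^2+D_{x_3}^2$ shows \cite{BG}.

\subsection{Microlocal results}

Let $P$ be a differential operator of order $m\geq1$ with analytic coefficients in an open set $U\subset\RR^n$. Let $p$ be its principal symbol and let $\rho_0=(x_0,\xi_0)\in T^*U\setminus0$. We write $\WF_\sigma$, $\sigma\geq1$, for the Gevrey wave front sets, so that $\WF_1=\WFa$. The property we study is
\begin{equation}\label{eq:H}
\forall\,u\in\mathscr D'(U)\qquad
\rho_0\notin\WF(u)\cup\WF_\sigma(Pu)\ \Longrightarrow\ \rho_0\notin\WF_\sigma(u).
\end{equation}

Suppose that $p$ is real. The point $\rho_0$ is \emph{radial} if $H_p=c\,\xi\cdot\partial_\xi$ at $\rho_0$ for some $c\neq0$. Changing the sign of $P$ we can arrange that $c>0$, so that $|\xi|$ increases along the flow. With this normalization $\rho_0$ is called \emph{stable} if for every conic neighbourhood $\Gamma$ of $\rho_0$, all forward null bicharacteristics starting sufficiently close to $\rho_0$ remain in $\Gamma$. This is Lyapunov stability in $p^{-1}(0)/\RR_+$. No attraction or nondegeneracy is required.

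\begin{theo}\label{t:2}
Suppose that $p$ is real, $p(\rho_0)=0$, $dp(\rho_0)\neq0$, and $\sigma\geq1$. Then \eqref{eq:H} holds if and only if $\rho_0$ is a stable radial point. More precisely:
\begin{enumerate}
\item[(i)] If $\rho_0$ is a stable radial point, then for every conic neighbourhood $\Gamma$ of $\rho_0$ there is another one, $\Gamma'$, such that for all $u\in\mathscr D'(U)$
\[
\Gamma\cap(\WF(u)\cup\WF_\sigma(Pu))=\emptyset\ \Longrightarrow\ \Gamma'\cap\WF_\sigma(u)=\emptyset.
\]
\item[(ii)] If it is not, there is $u\in C^\infty(U)$ such that $\rho_0\notin\WFa(Pu)$ and $\rho_0\in\WF_\sigma(u)$ for every $\sigma\geq1$.
\end{enumerate}
\end{theo}

The next result is \cite[Theorem 2]{GZ} with the assumption that $p$ is real removed. No sign condition is imposed on $\Im p$.

\begin{theo}\label{t:3}
Let $p$ be complex valued. Suppose that $\rho_0$ lies on a conic Lagrangian submanifold $\Lambda\subset T^*U\setminus0$ on which $H_p=c\,\xi\cdot\partial_\xi$, with $c:\Lambda\to\CC\setminus0$. Then \eqref{eq:H} holds for $\sigma=1$.
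\end{theo}

The method also applies to invariant sets, including sets of saddle type. The following statement should be regarded as a variant of the analytic radial estimate \cite[Proposition 4.13]{GGJ}, which likewise needs no smooth radial manifold.

\begin{theo}\label{t:4}
Let $P$ be an analytic differential operator with real principal symbol on an analytic manifold $X$. Let $K\subset T^*X\setminus0$ be a conic union of null bicharacteristics with $K/\RR_+$ compact. Assume that $H_pg>0$ on $K$ for some smooth $g>0$, homogeneous of degree one. Suppose that $u\in\mathscr D'(X)$ satisfies
\[
K\cap(\WF(u)\cup\WF_\sigma(Pu))=\emptyset,
\]
and that $K$ has a conic neighbourhood $\Gamma$ which contains no backward null bicharacteristic starting in $\WF_\sigma(u)\setminus K$. Then $K\cap\WF_\sigma(u)=\emptyset$.
\end{theo}

\noindent{\bf Remark.} We do not obtain a necessary and sufficient condition for complex $p$, and stability for $\Re p$ is not enough there. For example, $P=D_{x_1}(x_1+ix_2^2)$ annihilates the smooth function
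\[
u=\frac{e^{-1/x_2^2}}{x_1+ix_2^2}=-i\int_0^\infty e^{ix_1\xi_1-\xi_1x_2^2-1/x_2^2}\,d\xi_1 .
\]
At $\rho_0=(0,e_1)$ its transform \eqref{eq:T} is a multiple of the integral of a positive function. The region $x_2\sim\lambda^{-1/4}$ gives $|Tu(\lambda,\rho_0)|\geq e^{-C\sqrt\lambda}$, so $\rho_0\in\WFa(u)$.

\medskip
Theorem \ref{t:1} rests on the next lemma. Its proof follows the use of the \L ojasiewicz inequality by Haraux--Jendoubi \cite{HJ} and Absil--Kurdyka \cite{AK}.

\begin{lemm}\label{l:dyn}
For the operator in Theorem \ref{t:1}, $(0,\pm e_1)$ are stable radial points if and only if $b(0,x')\geq0$ for small $x'$.
\end{lemm}

\begin{proof}
As $p$ is even in $\xi$, it is enough to consider $(0,e_1)$. If $\partial_{x'}b(0)\neq0$, this point is not radial and $b(0,x')$ changes sign. So assume that $\partial_{x'}b(0)=0$ and, reflecting $x_1$ if necessary, that $\partial_{x_1}b(0)>0$. Put $\eta=\xi'/\xi_1$. The implicit function theorem gives
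\[
b(x)+q(x,\eta)=e(x,\eta)\,(x_1+E(x',\eta)),\qquad e>0,
\]
where $E$ is analytic and even in $\eta$, and $E''_{\eta\eta}(0)>0$. The function $V(x'):=E(x',0)$ has the sign of $b(0,x')$, and $V(0)=0$, $V'(0)=0$. In the coordinates $(x',\eta)$ on $p^{-1}(0)/\RR_+$, the flow of $-H_p$ is a positive reparametrization of
\begin{equation}\label{eq:damped}
\dot x'=-\partial_\eta E,\qquad\dot\eta=\partial_{x'}E-\eta .
\end{equation}
Near $0$ we have $\dot E=-\eta\cdot\partial_\eta E\leq-c|\eta|^2$ and $\frac d{dt}(\eta\cdot V')\geq\frac12|V'|^2-C|\eta|^2$. Put $F=E-\e\,\eta\cdot V'$, with $\e>0$ small, and $\omega=|\eta|+|V'|$. In a ball around $0$,
\[
\dot F\leq-c\omega^2,\qquad|(\dot x',\dot\eta)|\leq C\omega,\qquad|F|^{1-\theta}\leq C|dF|\leq C'\omega
\]
for some $0<\theta<1$. The third statement uses the \L ojasiewicz gradient inequality for the analytic function $F$.

If $V\geq0$ then $|V'|^2\leq CV$, so $F\geq0$ when $\e$ is small. Zeros of $F$ are then equilibria, and elsewhere $-\frac d{dt}F^\theta\geq c\omega$. The length of a trajectory in the ball is therefore at most a constant times the initial value of $F^\theta$. This gives stability.

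If $V(x'_j)<0$ and $x'_j\to0$, then on the trajectory from $(x'_j,0)$ we have $\dot F\leq-c|V(x_j')|^{2-2\theta}$ as long as it stays in the ball. Hence it leaves the ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
The only characteristic directions over $0$ are $\pm e_1$. In case (i), Lemma \ref{l:dyn} and Theorem \ref{t:2} give conic neighbourhoods of $(0,\pm e_1)$ which are independent of $u$ and do not meet $\WFa(u)$. They contain all characteristic points over some neighbourhood $U'$ of $0$. Since $\WFa(u)\subset p^{-1}(0)$ by \cite[Theorem 8.6.1]{H}, $u$ is analytic in $U'$. Part (ii) requires $Pu$ to be analytic in all directions and is proved in \S\ref{s:two}.
\end{proof}

\subsection{A proof in a special case}

Let $W(x')$ be a real analytic vector field vanishing to second order at $0$, and let
\[
P=-D_{x_1}x_1+W(x')\cdot D_{x'}+a,\qquad a\in\CC .
\]
The radial point $(0,e_1)$ is stable exactly when $0$ is a stable equilibrium of $W$. Let $u\in\mathscr S$ and $f=Pu$, and suppose that the Fourier transform in $x_1$ satisfies $|\hat f(\xi_1,x')|\leq e^{-\xi_1}$ for $\xi_1\geq1$, $|x'|<1$. Integrating $(\xi_1\partial_{\xi_1}+W+ia)\hat u=i\hat f$ gives
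\[
\hat u(\xi_1,x')=e^{iat}\hat u(e^t\xi_1,e^{tW}x')-i\int_0^te^{ias}\hat f(e^s\xi_1,e^{sW}x')\,ds .
\]
The first term tends to $0$ as $t\to\infty$, whatever $a$ is, because $u$ is smooth. If $0$ is stable and $x'$ is small, then $|e^{sW}x'|<1$ for all $s\geq0$, and we get $|\hat u|\leq Ce^{-\xi_1/2}$.

Thus smoothness supplies a boundary condition at infinite frequency. This is also the mechanism in \cite{GZ} and in the radial estimates of Melrose \cite{Me} and Vasy \cite{Va}. In \cite{GZ} it is implemented by an escape function built from Haber's normal form \cite{Ha}.

We use neither of these tools. Instead we follow a Gaussian wave packet until its frequency $\lambda$ has been multiplied by some $\mu>1$, expand it again in Gaussians, and repeat. At the $k$th step a jump of size $\e$ off the trajectory has weight $\exp(-c\e^2\mu^k\lambda)$. Only exponentially decreasing jumps matter, and a stable equilibrium remains stable under such perturbations.

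\subsection{Applications}

\noindent 1. \emph{Equations of mixed type in the plane.} Consider a second order analytic operator with real principal part whose discriminant has a simple zero at $0$. Completing a square and straightening a vector field puts it, up to sign, in the form \eqref{eq:mixed}. So Theorem \ref{t:1} settles the question for all such operators.

The models for a generic tangency between the characteristic direction and the curve of type change are $(x_1+kx_2^2)D_{x_1}^2+D_{x_2}^2$; see \cite{DT}, and \cite{GS} for the $C^\infty$ theory of isolated radial points. The eigenvalues of \eqref{eq:damped} solve $z^2+z+4k=0$. Smooth solutions are analytic at nodes and foci ($k>0$), but need not be at saddles ($k<0$). For $k>1/16$ the characteristic set contains no conic Lagrangian through the radial point.

\noindent 2. \emph{Complex Keldysh operators.} Let $P=x_1D_{x_1}^2+a(x)D_{x_1}+Q(x,D_{x'})$ have complex analytic coefficients, with $Q$ elliptic of order two in $x'$. Theorem \ref{t:3} applies to $\Lambda=\{x_1=0,\ \xi'=0\}$. Hence if $u$ is smooth and $Pu$ is analytic near $0$, then $u$ is analytic in a neighbourhood of $0$, which here may depend on $u$.

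\noindent 3. \emph{Horizons.} The last assumption of Theorem \ref{t:4} is automatic when $K$ is a sink. The theorem therefore covers the generalized radial sets of \cite{Va}, which may have nontrivial internal dynamics. The possibility of such an extension of \cite{GZ} was raised in the introduction of \cite{PV}.

\section{Preliminaries on FBI transforms and wave packets}

We write $\langle u,w\rangle=\int u\bar w$ and $s\cdot(x,\xi)=(x,s\xi)$. For $\alpha=(x,\xi)\in\RR^{2n}$, $\lambda\geq1$ and $u\in\mathscr S'$ put
\begin{equation}\label{eq:T}
Tu(\lambda,\alpha):=\langle u,e^{i\lambda\phi_\alpha}\rangle,\qquad
\phi_\alpha(y):=\xi\cdot(y-x)+\tfrac i2(y-x)^2 .
\end{equation}
We use the standard characterizations of wave front sets \cite{Sj,De,GJ}. A point $\rho\in T^*\RR^n\setminus0$ is outside $\WF(u)$ if and only if $Tu=\mathcal O(\lambda^{-\infty})$ uniformly near $\rho$. It is outside $\WF_\sigma(u)$ if and only if $|Tu|\leq C\exp(-\lambda^{1/\sigma}/C)$ near $\rho$. Fourier inversion gives
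\begin{equation}\label{eq:inv}
\langle u,w\rangle=c_n\lambda^{\frac{3n}2}\int_{\RR^{2n}}Tu(\lambda,\beta)\overline{Tw(\lambda,\beta)}\,d\beta,\qquad u\in\mathscr E',\ w\in C_c^\infty .
\end{equation}

\subsection{Wave packets}

A \emph{bounded family of packets} is a family of functions $w=\chi ae^{i\lambda\varphi}$, each with a parameter $\lambda\geq1$ and a \emph{centre} $\rho=(y_0,\eta_0)$ in a fixed bounded subset of $\RR^{2n}$. We require the following, with $r,C_0,C_1$ fixed. The functions $a$ and $\varphi$ are holomorphic in the complex ball $|y-y_0|<r$, where
\[
|a|\leq C_1,\qquad\|\varphi''\|\leq C_0,\qquad\Im\varphi''\geq1/C_0 .
\]
At the centre, $\varphi(y_0)\in\RR$ and $\varphi'(y_0)=\eta_0$. The cutoffs $\chi$ are bounded in $C_c^\infty$, supported in $|y-y_0|\leq r/2$, and equal to $1$ for $|y-y_0|\leq r/C_1$.

Shrinking the cutoffs changes $\langle u,w\rangle$ by $\mathcal O(e^{-\lambda/C})$. Up to such a change, the notion is invariant under analytic changes of variables. Also, a packet with parameter $\lambda$ and centre $\rho$ is a packet with parameter $\mu\lambda$ and centre $\mu^{-1}\cdot\rho$.

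\begin{lemm}\label{l:packet}
For $w$ in a bounded family of packets, $u\in\mathscr E'$ and $\e_0>0$,
\begin{equation}\label{eq:packet}
|\langle u,w\rangle|\leq C\lambda^n\int_{|\beta-\rho|\leq\e_0}e^{-c_0\lambda|\beta-\rho|^2}|Tu(\lambda,\beta)|\,d\beta+Ce^{-\lambda/C},
\end{equation}
where $c_0>0$ depends only on $C_0$. In particular, $\langle u,w\rangle=\mathcal O(e^{-\lambda^{1/\sigma}/C})$ if the centres lie in a compact subset of $T^*\RR^n\setminus0$ disjoint from $\WF_\sigma(u)$.
\end{lemm}

\begin{proof}
For $\beta=(x,\xi)$ we have $Tw(\lambda,\beta)=\int\chi ae^{i\lambda\psi}dy$, where
\[
\psi(y)=\varphi(y)-\xi\cdot(y-x)+\tfrac i2(y-x)^2 .
\]
Here $\|\psi''\|\leq C_0+1$, and for real $y$
\[
\Im\psi\geq\tfrac1{2C_0}|y-y_0|^2+\tfrac12|y-x|^2,\qquad|\Re\psi'-(\eta_0-\xi)|\leq C_0|y-y_0| .
\]
Let $\theta$ have the direction of $\eta_0-\xi$ and length $\min(|\eta_0-\xi|,r/4)$. Take a cutoff $0\leq\chi_1\leq1$, supported in $|y-y_0|<r/C_1$ and equal to $1$ on the ball of half that radius. We deform the contour to $y+is\chi_1(y)\theta$, with $s\in(0,1)$ small depending only on $C_0$. By Taylor's formula, on the new contour
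\[
\Im\psi\geq c_1\left(|y-y_0|^2+|y-x|^2+\chi_1(y)|\theta|^2\right),\qquad c_1=c_1(C_0)>0 .
\]
This has a positive lower bound where $\chi_1\neq1$ or $\theta\neq\eta_0-\xi$. Elsewhere it is at least $c_0(|y-y_0|^2+|\beta-\rho|^2)$. Hence
\[
|Tw(\lambda,\beta)|\leq C\lambda^{-\frac n2}e^{-c_0\lambda|\beta-\rho|^2}+Ce^{-\lambda/C}.
\]
Integration by parts also gives $|Tw|\leq C_k\lambda^{M_k}\langle\beta\rangle^{-2k}$ for every $k$. The geometric mean of the two bounds shows that $Tw=\mathcal O_k(e^{-\lambda/C}\langle\beta\rangle^{-k})$ for $|\beta-\rho|>\e_0$. Since $|Tu|\leq C\lambda^M\langle\beta\rangle^M$ for some $M$, \eqref{eq:packet} follows from \eqref{eq:inv}.
\end{proof}

\subsection{Propagation of wave packets}

Let $p^*(x,\xi)=\overline{p(\bar x,\bar\xi)}$ be the principal symbol of $P^*$, and let $\Phi_\tau=\exp(\tau H_{p^*})$ be its holomorphic flow. Put $\mathcal L=\{(z,iz):z\in\CC^n\}$, so that $\alpha+\mathcal L$ is the graph of $\phi_\alpha'$. A complex Lagrangian plane is called \emph{positive} if it is the graph of a matrix $B$ with $\Im B>0$. Real symplectic maps and positive dilations preserve positivity.

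The next lemma is a form of the analytic WKB construction of Sj\"ostrand \cite[\S9]{Sj}. We include the proof because it matters that no power of $\lambda$ is lost.

\begin{lemm}\label{l:wkb}
Let $\alpha_0\in T^*U$ and $\tau_0\in\CC$. Suppose that for $0\leq t\leq1$ the point $\Phi_{t\tau_0}(\alpha_0)$ lies in $T^*U$, and that $d\Phi_{t\tau_0}(\alpha_0)\mathcal L$ is positive, with matrix $B_t$. Then for $(\alpha,\tau)\in\RR^{2n}\times\CC$ near $(\alpha_0,\tau_0)$ there is a unique small $z_t\in\CC^n$ for which
\[
\rho_t:=\Phi_{t\tau}(\alpha+(z_t,iz_t))
\]
is real. There are $\ell_t\in\RR$ and a bounded family of packets $w_t$ with centres $\rho_t$ such that, for $u\in\mathscr E'(U)$,
\begin{equation}\label{eq:wkb}
|Tu(\lambda,\alpha)|\leq e^{\lambda\ell_1}|\langle u,w_1\rangle|+|\tau|\int_0^1e^{\lambda\ell_t}|\langle Pu,w_t\rangle|\,dt+Ce^{-\lambda/C}.
\end{equation}
The functions $z_t,\ell_t$ are smooth in $(t,\alpha,\tau)$, they vanish if the curve $t\mapsto\Phi_{t\tau}(\alpha)$ is real, and $|d_\alpha\ell_t|\leq2|z_t|$. By shrinking the neighbourhoods, the Hessian of the phase of $w_t$ can be kept arbitrarily close to $B_t$.
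\end{lemm}

\begin{proof}
Write $\Phi_{t\tau_0}(\alpha_0)=(x(t),\xi(t))$. Near this point $\Phi_{t\tau}(\alpha+\mathcal L)$ is a graph over a complex ball around $x(t)$ of fixed radius. Hamilton--Jacobi theory gives a solution, holomorphic in $y$ in that ball, of
\[
\partial_t\varphi+\tau p^*(y,\partial_y\varphi)=0,\qquad\varphi|_{t=0}=\phi_\alpha .
\]
Along a real trajectory $(y(t),\eta(t))$, Euler's identity gives $\frac d{dt}\varphi=(1-\frac1m)\eta\cdot\dot y\in\RR$. So at $(\alpha_0,\tau_0)$ the restriction of $\Im\varphi$ to real $y$ has the nondegenerate minimum $0$ at $x(t)$. For nearby parameters it has a unique minimum point $y_t$, and $(y_t,\partial_y\varphi(t,y_t))$ is the real point $\rho_t$. We put $\ell_t=-\Im\varphi(t,y_t)$. If $\Phi_{t\tau}(\alpha)$ is real for all $t$, then $z_t=0$ and $\ell_t=0$.

Differentiating the eikonal equation shows that $d_\alpha\varphi$ is constant along characteristics. Since $y_t$ is a critical point of $\Im\varphi$, we obtain, for $\alpha=(x,\xi)$,
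\[
d_\alpha\ell_t=-\Im(d_\alpha\phi_\alpha)(x+z_t)=-\Im\big(z_t\cdot(d\xi-i\,dx)\big).
\]
Thus $|d_\alpha\ell_t|\leq2|z_t|$.

To construct the amplitude we write
\[
e^{-i\lambda\varphi}(\partial_t+i\tau\lambda^{1-m}P^*)e^{i\lambda\varphi}=L+\sum_{l=1}^{m-1}\lambda^{-l}Q_l .
\]
Here $L$ is $\partial_t+\tau\partial_\xi p^*(y,\partial_y\varphi)\cdot\partial_y$ plus a function, and $Q_l$ is a differential operator in $y$ of order at most $l+1$. We take the initial point of the characteristic as the space variable and conjugate by the solution of $La=0$, $a|_{t=0}=1$. Then $L=\partial_t$, and the $Q_l$ keep their form, with bounded holomorphic coefficients in a fixed polydisc.

Put $a_0=1$, $a_j=0$ for $j<0$, and $a_j=-\sum_l\int_0^tQ_la_{j-l}$ for $j\geq1$. Then $a_j$ is a sum of at most $2^j$ terms
\[
\pm\int_{0<t_k<\dots<t_1<t}Q_{l_1}(t_1)\cdots Q_{l_k}(t_k)1\,dt_1\cdots dt_k,\qquad l_1+\dots+l_k=j .
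\]
We apply Cauchy's estimates, giving up a fraction $1/(2j)$ of the radius for each factor. On the polydisc of half the radius, such a term is bounded by $(Cj)^{j+k}/k!$. As $j^k/k!\leq e^j$, we get $|a_j|\leq(C_2j)^j$. Hence $a=\sum_{j\leq\lambda/(eC_2)}\lambda^{-j}a_j$ is bounded, and it solves the full transport equation up to a holomorphic error $\mathcal O(e^{-\lambda/C_3})$ on a smaller polydisc.

Return to the original variables and put $w_t=e^{-\lambda\ell_t}\chi(y-x(t))ae^{i\lambda\varphi}$, where $\chi$ has small support and equals $1$ near $0$. For parameters close enough to $(\alpha_0,\tau_0)$ these functions form a bounded family of packets. Moreover, $\ell_t\leq1/(2C_3)$, and $\Im\varphi$ has a positive lower bound where $d\chi\neq0$. Therefore
\[
(\partial_t+i\tau\lambda^{1-m}P^*)(e^{\lambda\ell_t}w_t)=\mathcal O(e^{-\lambda/C})_{C_c^\infty},\qquad
\langle u,w_0\rangle=Tu(\lambda,\alpha)+\mathcal O(e^{-\lambda/C}).
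\]
Pairing with $u$ and integrating in $t$ gives \eqref{eq:wkb}.
\end{proof}

\subsection{An iteration lemma}\label{s:iter}

Let $(Y,d)$ be a metric space, $N\subset Y$, $\kappa:N\to Y$, and $\mu>1$. A \emph{$\delta$-chain} is a finite sequence $\alpha_0,\dots,\alpha_k\in Y$ with
\[
\alpha_j\in N,\qquad d(\alpha_{j+1},\kappa(\alpha_j))\leq\delta\mu^{-j/4},\qquad0\leq j<k .
\]
If $\alpha_k\notin N$, we call $\alpha_k$ an \emph{exit point}. We consider functions $v:[1,\infty)\times Y\to[0,\infty)$ such that, for all $\alpha\in N$, $\lambda\geq1$ and $0<\e\leq\e_0$,
\begin{equation}\label{eq:step}
\begin{gathered}
v(\lambda,\alpha)\leq A\sup_{d(\beta,\kappa(\alpha))\leq\e}v(\mu\lambda,\beta)+Ce^{-\e^2\lambda/C}+Ce^{-\lambda^{1/\sigma}/C},\\
\sup_Yv(\lambda,\cdot)=\mathcal O(\lambda^{-\infty}).
\end{gathered}
\end{equation}
The constants do not depend on $\alpha,\lambda,\e$.

\begin{lemm}\label{l:iter}
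Assume \eqref{eq:step}, and let $N_0\subset N$ and $0<\delta\leq\e_0$. Suppose that $v\leq Ce^{-\lambda^{1/\sigma}/C}$ at all exit points, if any, of $\delta$-chains starting in $N_0$. Then $v\leq C'e^{-\lambda^{1/\sigma}/C'}$ on $N_0$.
\end{lemm}

\begin{proof}
Fix $\lambda$. Let $v_k$ be the supremum of $v(\mu^k\lambda,\alpha_k)$ over all $\delta$-chains $\alpha_0,\dots,\alpha_k$ starting in $N_0$, with $\sup\emptyset=0$. If $\alpha_k\in N$ we apply \eqref{eq:step} with $\e=\delta\mu^{-k/4}$, and otherwise we use the hypothesis. With $\nu=\mu^{1/(2\sigma)}>1$, and $C$ now depending on $\delta$, this gives
\[
v_k\leq Av_{k+1}+C\exp(-\nu^k\lambda^{1/\sigma}/C).
\]
By the second line of \eqref{eq:step}, $A^kv_k\to0$. Since $2\nu^k\lambda^{1/\sigma}\geq\nu^k+\lambda^{1/\sigma}$, we conclude that
\[
v_0\leq Ce^{-\lambda^{1/\sigma}/2C}\sum_{k\geq0}A^ke^{-\nu^k/2C}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{t:2}(i) and \ref{t:4}}

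\subsection{One step along the flow}

Let $p$ be real, on an analytic manifold $X$, and let $g>0$ be smooth and homogeneous of degree one. Let $Y\subset T^*X\setminus0$ be a compact set on which $H_pg>0$, and let $d$ be a Riemannian distance on $T^*X$. Near $Y$ put
\[
Z:=\frac g{H_pg}H_p-\xi\cdot\partial_\xi,\qquad\text{so that}\quad Zg=0,\quad Zp=-mp .
\]
The two terms of $Z$ commute. Hence
\begin{equation}\label{eq:kappa}
\kappa(\alpha):=\exp((\log\mu)Z)(\alpha)=\mu^{-1}\cdot\exp(\tau(\alpha)H_p)(\alpha)
\end{equation}
with a smooth $\tau(\alpha)>0$.

Cover the projection $\pi(Y)\subset X$ by finitely many open sets $U_j$, each relatively compact in an analytic chart. Take cutoffs $\chi_j$ supported in these charts and equal to $1$ near $\overline U_j$. Put
\[
v(\lambda,\alpha):=\max\{|T(\chi_ju)(\lambda,\alpha)|:\pi(\alpha)\in U_j\},
\]
where each transform is computed in the corresponding chart.

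\begin{prop}\label{p:step}
Let $N$ be a compact subset of the interior of $Y$. There are $\mu>1$ and $\e_0>0$ such that the trajectories of $Z$ starting in $N$ stay in $Y$ for time $\log\mu$, and such that \eqref{eq:step} holds whenever $Y\cap(\WF(u)\cup\WF_\sigma(Pu))=\emptyset$.
\end{prop}

\begin{proof}
Take $\mu$ so close to $1$ that these trajectories stay in the interior of $Y$, and that those starting over $\overline U_j$ stay over the interior of $\{\chi_j=1\}$. The second line of \eqref{eq:step} holds because $Y\cap\WF(u)=\emptyset$.

For $\alpha\in N$ over $\overline U_j$ we apply Lemma \ref{l:wkb} in the $j$th chart, with $\tau=\tau(\alpha)$. Its hypotheses hold because the flow is real. For the same reason $\ell_t=0$ and $\rho_t=\exp(t\tau H_p)(\alpha)$. By compactness, all the packets can be taken from one bounded family. Their centres lie in the compact set $[1,\mu]\cdot Y$, so Lemma \ref{l:packet} gives $\langle Pu,w_t\rangle=\mathcal O(e^{-\lambda^{1/\sigma}/C})$.

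By \eqref{eq:kappa}, $w_1$ is a packet with parameter $\mu\lambda$ and centre $\kappa(\alpha)$. A ball of fixed radius around $\kappa(\alpha)$ lies in $Y$ and over one of the sets $U_k$. Applying Lemma \ref{l:packet} in that chart, we find
\begin{equation}\label{eq:mean}
v(\lambda,\alpha)\leq C\lambda^n\int_{d(\beta,\kappa(\alpha))\leq\e_0}e^{-c\lambda d(\beta,\kappa(\alpha))^2}v(\mu\lambda,\beta)\,d\beta+Ce^{-\lambda^{1/\sigma}/C}.
\end{equation}
The Gaussian kernel has bounded mass, and its mass outside the ball of radius $\e$ is $\mathcal O(e^{-c\lambda\e^2/2})$. As $v$ is bounded, \eqref{eq:step} follows.
\end{proof}

\subsection{Stable radial points}

The following shadowing statement is proved by Perron's classical fixed point argument.

\begin{lemm}\label{l:shadow}
Let $0$ be a Lyapunov stable fixed point of a $C^1$ map $F$ defined near $0\in\RR^d$, and let $0<\theta<1$. For every $\e>0$ there is $\delta>0$ such that every finite sequence with $|z_0|\leq\delta$ and $|z_{j+1}-F(z_j)|\leq\delta\theta^j$ stays in $|z|\leq\e$.
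\end{lemm}

\begin{proof}
Let $M=dF(0)$. Choose $\nu\in(\theta,1)$ which is not the modulus of an eigenvalue of $M$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of the circle of radius $\nu$. On sequences with the norm $\sup_{j\geq0}\nu^{-j}|e_j|$, the operator $w\mapsto(w_{j+1}-Mw_j)_j$ has the bounded right inverse
\[
(Re)_j=\sum_{i<j}M^{j-1-i}\Pi_-e_i-\sum_{i\geq j}M^{j-1-i}\Pi_+e_i .
\]
It suffices to treat small $\e$, and to consider the sequence up to its first exit from $|z|\leq\e$. We may therefore modify $F$ outside a small ball, so that $F=M+G$ on $\RR^d$ with $\operatorname{Lip}G\leq1/(2\|R\|)$.

Continue the sequence as an orbit of $F$ and put $e_j=z_{j+1}-F(z_j)$. By the contraction principle, the equation $w=R(G(z+w)-G(z)-e)$ has a solution with $|w_j|\leq2\|R\|\delta\nu^j$. Then $z_j+w_j$ is an orbit of $F$ starting within $\mathcal O(\delta)$ of $0$. For small $\delta$, stability gives $|z_j+w_j|\leq\e/2$, and also $|w_j|\leq\e/2$.
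\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}(i)]
Take $g=|\xi|$ and assume that $|\xi_0|=1$. Since $dp(\rho_0)\neq0$, there are coordinates $(g,s,z)$ near $\rho_0=(1,0,0)$, with $s=p/g^m$ and with $z\in\RR^{2n-2}$ homogeneous of degree zero. Let $N\subset Y\subset\Gamma$ be small closed balls around $\rho_0$ of different radii, and apply Proposition \ref{p:step}. We have
\[
\kappa(g,s,z)=(g,\ \mu^{-m}s,\ F(z)+\mathcal O(s)),
\]
and $0$ is a stable fixed point of $F$ by assumption.

Along a $\delta$-chain starting in $N_0=\{d(\cdot,\rho_0)<\delta\}$, using $\mu^{-m}<\mu^{-1/4}$, we get
\[
|g_j-1|\leq C\delta,\qquad|s_j|\leq C\delta\mu^{-j/4},\qquad|z_{j+1}-F(z_j)|\leq C\delta\mu^{-j/4}.
\]
By Lemma \ref{l:shadow} there are no exit points if $\delta$ is small, and $\delta$ does not depend on $u$. Lemma \ref{l:iter} now shows that $\WF_\sigma(u)$ does not meet the cone $\Gamma'$ generated by $N_0$.
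\end{proof}

\subsection{Invariant sets}

\begin{proof}[Proof of Theorem \ref{t:4}]
The set $K_1=K\cap\{g=1\}$ is compact and invariant under $Z$. Let $N_1$ and $Y$ be its closed neighbourhoods of radii $r$ and $2r$. We take $r$ so small that $Y\subset\Gamma\cap\{H_pg>0\}$ and $Y$ misses $\WF(u)\cup\WF_\sigma(Pu)$. Apply Proposition \ref{p:step} to $N_1$, and put
\begin{gather*}
S=Y\cap\WF_\sigma(u),\qquad N=\{\alpha\in N_1:d(\alpha,S)\leq\delta\},\\
N_0=\{\alpha:d(\alpha,K_1\cap S)<\delta\}.
\end{gather*}
We claim that for small $\delta$, all exit points of $\delta$-chains starting in $N_0$ satisfy $d(\cdot,S)\geq\delta$.

Otherwise there are such chains, with $\delta\to0$, whose exit points lie outside $N_1$ and converge to some $\beta_0\in S$. Since $g\circ\kappa=g$ and the jumps add up to $\mathcal O(\delta)$, we have $g(\beta_0)=1$. Hence $\beta_0\notin K$. The lengths of the chains tend to infinity because $K_1$ is invariant. Reading the chains backwards and taking a diagonal subsequence, we obtain $\beta_1,\beta_2,\ldots\in N_1$ with $\kappa(\beta_{l+1})=\beta_l$. So the backward trajectory of $Z$ from $\beta_0$ stays in $Y\subset\Gamma$. As $Zp=-mp$, this forces $p(\beta_0)=0$, and we have contradicted the hypothesis on $\Gamma$.

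The exit points thus lie in a compact set disjoint from $\WF_\sigma(u)$. Lemma \ref{l:iter} gives $N_0\cap\WF_\sigma(u)=\emptyset$, and so $K_1\cap S=\emptyset$.
\end{proof}

\section{Proofs of Theorems \ref{t:2}(ii) and \ref{t:1}(ii)}

We solve the equation with complex absorption, in the manner of \cite{Va}. If all smooth solutions were Gevrey regular, Baire's theorem would give an estimate which is incompatible with the propagation of $C^\infty$ singularities.

We denote by $\Psi^m$ the classical pseudodifferential operators on $\RR^n$ with symbol estimates uniform in $x$, and by $\|\cdot\|_s$ the norm of $H^s$. Besides the sharp G\aa rding inequality we need two standard facts about an operator $L\in\Psi^m$ with principal symbol $l_1+il_2$.
\begin{enumerate}
\item[(a)] Suppose that $l_2=0$ near a compact segment of a null bicharacteristic of $l_1$ which projects injectively to the cosphere bundle. Then for every $s$ there is a compactly supported $v\in H^s$ such that $\WF(v)$ is the cone over the segment and $\WF(Lv)$ is the cone over its end points \cite[Theorem 26.1.5]{H}.
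\item[(b)] Suppose that $l_2\geq0$ and that $\gamma:[t_0,t_1]\to T^*\RR^n\setminus0$ is an integral curve of $H_{l_1}$ which misses $\WF(Lu)$. If $\gamma(t_1)\notin\WF(u)$, then $\gamma(t_0)\notin\WF(u)$; see \cite[Theorem E.47]{DZ} and \cite[\S2.5]{Va}.
\end{enumerate}

\subsection{A general construction}

\begin{prop}\label{p:nec}
Let $A\in\Psi^0$, and let $L\in\Psi^m$, $m\geq1$, have principal symbol $l_1+il_2$ with $l_2\geq0$. Assume that for some $c>0$, at every point
\begin{equation}\label{eq:dich}
l_2\geq c|\xi|^m\qquad\text{or}\qquad H_{l_1}|\xi|\geq c|\xi|^m .
\end{equation}
Assume also that arbitrarily close to $\rho_0$ there start null bicharacteristics $\gamma:[0,t_2]\to T^*\RR^n\setminus0$ of $l_1$, projecting injectively to the cosphere bundle, such that for some $0<t_1<t_2$
\[
l_2=0\ \text{near }\gamma([0,t_1]),\qquad A\text{ is elliptic at }\gamma(t_1),\qquad l_2(\gamma(t_2))>0 .
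\]
Then there are $u,f\in H^\infty$ and $\theta\in C_c^\infty$ such that $(L+i\theta(D))u=Af$ and $\rho_0\in\WF_\sigma(u)$ for all $\sigma\geq1$.
\end{prop}

\begin{proof}
\emph{Step 1: a solution operator.} By \eqref{eq:dich}, for some $C_4$ and some $c'>0$,
\[
k:=H_{l_1}\log|\xi|+C_4l_2/|\xi|\geq c'|\xi|^{m-1}.
\]
For $s\geq0$ put $G_s=1-\frac12sC_4\langle D\rangle^{-1}$. With $k$ cut off near $\xi=0$, the calculus gives
\[
\Im\big(\langle D\rangle^sL\langle D\rangle^{-s}\big)\equiv G_s(\Im L)G_s+s\Re\Op(k)\pmod{\Psi^{m-2}}.
\]
We apply the sharp G\aa rding inequality to $\Im L$ and to $\Op(k)-c'\langle D\rangle^{m-1}$. It bounds the left side from below by $(c's-C)\langle D\rangle^{m-1}-C_s\langle D\rangle^{m-2}$, with $C$ independent of $s$. Hence there are $s_0$ and $0\leq\theta\in C_c^\infty$ such that $\widetilde L=L+i\theta(D)$ satisfies, for $u\in H^\infty$ and $s\geq s_0$,
\begin{equation}\label{eq:coerc}
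\Im\langle\widetilde Lu,u\rangle_{H^{s_0}}\geq\|u\|_{s_0}^2,\qquad
\Im\langle\widetilde Lu,u\rangle_{H^s}\geq\|u\|_s^2-C_s\|u\|_{s_0}^2 .
\end{equation}

Let $\Pi_j=\mathbf 1_{|D|\leq j}$, which is an orthogonal projection in every $H^s$, and let $f\in H^\infty$. By the first inequality and the Lax--Milgram lemma, $\Pi_j\widetilde Lu_j=\Pi_jf$ has a solution $u_j\in\Pi_jL^2$. By \eqref{eq:coerc}, $\|u_j\|_s\leq C_s\|f\|_s$ for all $s\geq s_0$. A weak limit solves $\widetilde Lu=f$ in $H^\infty$, and this solution is unique by \eqref{eq:coerc}. We obtain a linear right inverse $R:H^\infty\to H^\infty$ of $\widetilde L$, which extends continuously to each $H^s$, $s\geq s_0$.

\emph{Step 2: a uniform estimate.} Suppose that the conclusion fails. Then the Fr\'echet space $H^\infty$ is the union over $j\geq1$ of the closed, convex, balanced sets
\[
\big\{f:\ |TRAf(\lambda,\alpha)|\leq j\exp(-\lambda^{1/j}/j)\ \text{ for }\lambda\geq1,\ |\alpha-\rho_0|<1/j\big\}.
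\]
By Baire's theorem one of them is a neighbourhood of $0$. So for some $s\geq s_0$ we have $|TRAf|\leq C\|f\|_s\exp(-\lambda^{1/j}/j)$ on the ball $B=\{|\alpha-\rho_0|<1/j\}$. This estimate extends by density to $f\in H^s$. Consequently
\begin{equation}\label{eq:baire}
\WF(RAf)\cap B=\emptyset\qquad\text{for all }f\in H^s .
\end{equation}

\emph{Step 3: a contradiction.} Choose $\gamma$ with $\gamma(0)\in B$, and take $v\in H^{s+m}$ from (a) for the segment $\gamma([0,t_1])$. Let $A'\in\Psi^0$ be a microlocal inverse of $A$ at $\gamma(t_1)$. Put $f=A'Lv\in H^s$ and $u=RAf$. Then
\[
L(u-v)=(AA'-I)Lv-i\theta(D)u .
\]
The wave front set of the right side lies in the ray through $\gamma(0)$, so it misses $\gamma((0,t_2])$. Since $L$ is elliptic at $\gamma(t_2)$, (b) shows that $\WF(u-v)$ misses $\gamma((0,t_2])$. Therefore $\gamma((0,t_1])\subset\WF(u)$, which contradicts \eqref{eq:baire}.
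\end{proof}

\subsection{Choice of the absorption}\label{s:two}

We take $x_0=0$. Let $\psi_r(x)\geq0$ be smooth, vanish exactly for $|x|\leq r$, and equal $1$ for large $x$.

\begin{proof}[Proof of Theorem \ref{t:2}(ii)]
We first arrange that $H_p|\xi|>0$ at $\rho_0$. For a radial point this is the normalization used to define stability. Suppose that $\rho_0$ is not radial. A quadratic change of coordinates adds $S\partial_\xi p(\rho_0)$ to $\partial_xp(\rho_0)$, with an arbitrary symmetric matrix $S$. So we may assume that $\partial_xp(\rho_0)\neq0$. After a linear change $\xi_0\cdot\partial_xp(\rho_0)\neq0$, and we then choose the sign of $P$.

Normalize $|\xi_0|=1$ and put $\Gamma_r=\{|x|<r,\ |\xi/|\xi|-\xi_0|<r\}$. For small $\e$ we have $H_p|\xi|>0$ on $\overline\Gamma_{4\e}$, and there are forward null bicharacteristics which start arbitrarily close to $\rho_0$ and leave $\Gamma_{4\e}$. In the nonradial case we can use the one through $\rho_0$.

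Let $A_r=\psi_r(x)+\widetilde\psi_r(D)$. Here $\widetilde\psi_r\geq0$ is smooth, and for $|\xi|\geq1$ it is homogeneous of degree $0$ and vanishes exactly when $|\xi/|\xi|-\xi_0|\leq r$. For $f\in H^\infty$ the function $\psi_rf$ vanishes near $0$, and the Fourier transform of $\widetilde\psi_r(D)f$ vanishes for large $\xi$ in a cone around $\xi_0$. The transforms \eqref{eq:T} of both are exponentially small near $\rho_0$. Thus
\begin{equation}\label{eq:Ar}
\rho_0\notin\WFa(A_rf).
\end{equation}

Take a real $\chi\in C_c^\infty(U)$ equal to $1$ near $|x|\leq4\e$, and put
\[
L=\chi P+iA_{3\e}\langle D\rangle^m,\qquad A=A_\e .
\]
Then \eqref{eq:dich} holds. For an escaping bicharacteristic let $t_1$ and $t_2$ be the first times at which it reaches $\partial\Gamma_{2\e}$ and $\partial\Gamma_{4\e}$. Its projection to the cosphere bundle is injective on $[0,t_2]$, since a periodic curve would have reached its end point earlier. Proposition \ref{p:nec} gives $u\in H^\infty$ with $\rho_0\in\WF_\sigma(u)$ for all $\sigma$, and
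\[
\chi Pu=A_\e f-iA_{3\e}\langle D\rangle^mu-i\theta(D)u .
\]
The last term is entire, so \eqref{eq:Ar} shows that $\rho_0\notin\WFa(Pu)$. We cut $u$ off near $0$ and return to the original coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}(ii)]
Here the absorption in $\xi$ is supplied by $P$ itself. Reflecting $x_1$, we may assume that $\partial_{x_1}b(0)\geq0$. Then $db(0)$ is not a negative multiple of $\xi_0:=dx_1$, so after a linear change of variables $\xi_0\cdot db(0)>0$. The form $p(0,\cdot)\geq0$ vanishes only on $\RR\xi_0$, and $\partial_xp(0,\pm\xi_0)=db(0)$.

Choose small disjoint closed circular cones $\mathcal C_\pm$ around $\pm\xi_0$, and then $\e$ small, so that for $|x|\leq5\e$
\[
\pm\xi\cdot\partial_xp>0\ \text{ on }\mathcal C_\pm,\qquad p>0\ \text{ outside the interiors of }\mathcal C_\pm .
\]
The sets $\{p=0,\ \xi\in\mathcal C_+,\ |x|<4\e\}$ form a basis of conic neighbourhoods of $\rho_0=(0,\xi_0)$ in $p^{-1}(0)$. By Lemma \ref{l:dyn}, for small $\e$ there are forward null bicharacteristics of $-p$ which start arbitrarily close to $\rho_0$ and reach $|x|=4\e$.

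Let $\vartheta\in C^\infty(\RR^n;[0,\pi])$. For $|\xi|\geq1$ we require it to be homogeneous of degree $0$, equal to $\pi$ on $\mathcal C_+$ and to $0$ on $\mathcal C_-$, and strictly between these values elsewhere. Let $0\leq\chi\leq1$ be supported in $|x|<5\e$ and equal to $1$ near $|x|\leq4\e$. Put
\[
L=e^{i\vartheta(D)}\Big(\chi P+i\psi_{3\e}(x)e^{-i\vartheta(D)}\langle D\rangle^2\Big),\qquad A=e^{i\vartheta(D)}\psi_\e(x).
\]
Then $l_1=\chi p\cos\vartheta$ and $l_2=\chi p\sin\vartheta+\psi_{3\e}|\xi|^2\geq0$. The symbol $l_2$ vanishes exactly when $|x|\leq3\e$ and $\xi\in\mathcal C_\pm$. At such points $H_{l_1}|\xi|=\pm\xi\cdot\partial_xp/|\xi|>0$, so \eqref{eq:dich} follows by compactness.

The escaping bicharacteristics stay in the interior of $\mathcal C_+$ while $|x|\leq4\e$, and there $l_1=-p$. Proposition \ref{p:nec} applies, with $t_1$ and $t_2$ the first times at which $|x|=2\e$ and $|x|=4\e$. In $|x|<\e$ the resulting function satisfies $Pu=-ie^{-i\vartheta(D)}\theta(D)u$, and the right side is entire.
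\end{proof}

\section{Proof of Theorem \ref{t:3}}

For complex $p$ the factors $e^{\lambda\ell_t}$ in \eqref{eq:wkb} can grow exponentially. We choose coordinates in which $\ell_1$ is at most a small multiple of the squared distance to $\Lambda$. The contraction towards $\Lambda$ then compensates for this growth.

\subsection{Choice of coordinates}

Dividing $P$ by a constant, we assume that $c(\rho_0)=1$. Let $\tau_0=\int_1^4s^{-m}ds$, and let $s(t)$ solve $\dot s=\tau_0s^m$, $s(0)=1$. Then $s(1)=4$. On $\Lambda$ we have $H_{p^*}=\bar c\,\xi\cdot\partial_\xi$. By homogeneity, the flow moves each $\rho\in\Lambda$ along its complexified ray, and
\begin{equation}\label{eq:ray}
\Phi_{t\tau(\rho)}(\rho)=s(t)\cdot\rho,\qquad\tau(\rho):=\tau_0/\overline{c(\rho)}.
\end{equation}

Let $M_t$ be the differential of $s(t)^{-1}\cdot\Phi_{t\tau_0}$ at $\rho_0$. It is complex linear and multiplies the symplectic form by $s(t)^{-1}$. Consider the real flag
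\[
E_1=\RR\,\xi\cdot\partial_\xi\ \subset\ E_2=T_{\rho_0}\Lambda\ \subset\ E_3=E_1^\perp\ \subset\ E_4=T_{\rho_0}(T^*U),
\]
where $\perp$ is the symplectic complement. In what follows these spaces are complexified when $M_t$ acts on them. Since the flow preserves $H_{p^*}$, the map $M_t$ acts on $E_1$ as $s^{m-1}$. Since points of $\Lambda$ move along rays, $M_t$ preserves $E_2$ and acts as the identity on $E_2/E_1$. By duality it preserves $E_3$, and acts on $E_3/E_2$ as $s^{-1}$ and on $E_4/E_3$ as $s^{-m}$.

Choose a real symplectic basis $e_j,f_j$, $1\leq j\leq n$, such that $e_1$ spans $E_1$ and the $e_j$ span $E_2$. For small $h>0$ replace it by the symplectic basis
\begin{equation}\label{eq:basis}
h^{-2}e_1,\qquad h^{-1}e_j\ \ (j\geq2),\qquad hf_j\ \ (j\geq2),\qquad h^2f_1 .
\end{equation}
As $M_t$ is block triangular, in this basis
\begin{equation}\label{eq:diag}
M_t=D_t+\mathcal O(h),\qquad D_t=\operatorname{diag}(s^{m-1},\,I,\,s^{-1}I,\,s^{-m}).
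\end{equation}

We can choose analytic coordinates near $x_0$ in which \eqref{eq:basis} is orthonormal for the Euclidean metric of $\RR^{2n}$. Indeed, since $\xi_0\neq0$, linear and quadratic changes of variables induce at $\rho_0$ all linear symplectic maps which preserve the vertical subspace. By the Iwasawa decomposition, every symplectic matrix is the product of such a map and an orthogonal one. We define $T$ using these coordinates.

The maps $D_t$ are real and multiply the symplectic form by a positive number. They and their inverses are bounded independently of $h$. So the planes $D_t\mathcal L$, and for small $h$ the planes $M_t\mathcal L$, lie in a fixed compact set of positive planes. Hence Lemma \ref{l:wkb} applies at $(\rho_0,\tau_0)$.

We regard $w_1$ as a packet with parameter $4\lambda$. By the last statement of Lemma \ref{l:wkb}, its constant $C_0$ can be taken independent of $h$. The same is then true of the constant $c_0$ in Lemma \ref{l:packet}. Neighbourhoods may depend on $h$, but the constants in expressions $\mathcal O(h)$ below do not.

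\subsection{A weighted estimate}

For $\rho\in\Lambda$ near $\rho_0$ put $\mathcal K_\rho=\frac14\cdot\Phi_{\tau(\rho)}$. By \eqref{eq:ray} and \eqref{eq:diag}, $\mathcal K_\rho(\rho)=\rho$ and $d\mathcal K_\rho=D_1+\mathcal O(h)$ in a complex neighbourhood of $\rho_0$.

Apply Lemma \ref{l:wkb} with $\tau=\tau(\rho)$. The centre of $w_1$, as a packet with parameter $4\lambda$, is the real point
\[
\mathcal K_\rho(\alpha+(z_1,iz_1))=\rho+D_1\big(\alpha-\rho+(z_1,iz_1)\big)+\mathcal O(h)(|\alpha-\rho|+|z_1|).
\]
Taking imaginary parts and using $|\Im(z_1,iz_1)|=|z_1|$, we find $|z_1|=\mathcal O(h)|\alpha-\rho|$. By \eqref{eq:ray}, $\ell_1=0$ at $\alpha=\rho$, and we know that $|d_\alpha\ell_1|\leq2|z_1|$. So the centre and $\ell_1$ are, respectively,
\[
\rho+D_1(\alpha-\rho)+\mathcal O(h)|\alpha-\rho|\qquad\text{and}\qquad\mathcal O(h)|\alpha-\rho|^2 .
\]

Now let $\rho=\alpha^\flat$ be the point of $\Lambda$ nearest to $\alpha$. Put $r(\alpha)=|\alpha-\alpha^\flat|$, and denote the centre and $\ell_1$ by $\kappa(\alpha)$ and $\ell(\alpha)$. For $\alpha$ near $\rho_0$, the vector $\alpha-\alpha^\flat$ makes an angle at most $h$ with the span of the $f_j$. On that span $\|D_1\|\leq\frac14$. Put $\gamma=c_0/4$, and fix $h$ so small that
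\begin{equation}\label{eq:contr}
|\kappa(\alpha)-\alpha^\flat|\leq\tfrac13r(\alpha),\qquad|\ell(\alpha)|\leq\tfrac19\gamma\,r(\alpha)^2 .
\end{equation}
Then $r(\beta)\leq|\beta-\kappa(\alpha)|+\frac13r(\alpha)$, and therefore
\begin{equation}\label{eq:weight}
\ell(\alpha)+4\gamma r(\beta)^2-\gamma r(\alpha)^2\leq2c_0|\beta-\kappa(\alpha)|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:3}]
Let $\rho_0\notin\WF(u)\cup\WFa(Pu)$. After a cutoff we may assume that $u$ has compact support in the coordinate patch. Let $Y$ be a small closed ball around $\rho_0$, of radius $2\e_0$, which misses both wave front sets. Put
\[
v(\lambda,\alpha):=e^{-\gamma\lambda r(\alpha)^2}|Tu(\lambda,\alpha)|.
\]
Then $v=\mathcal O(\lambda^{-\infty})$ on $Y$.

For $\alpha$ near $\rho_0$ the centres of the $w_t$ are close to $[1,4]\cdot\rho_0$. So $\langle Pu,w_t\rangle$ is exponentially small by Lemma \ref{l:packet}. Since $\ell_t\to0$ as $\alpha\to\rho_0$, there is a ball $N$ around $\rho_0$ on which this term, and the error term in \eqref{eq:packet} for $w_1$, remain exponentially small after multiplication by $e^{\lambda\ell_t}$. For $\alpha\in N$, \eqref{eq:wkb} and \eqref{eq:packet} then give
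\[
|Tu(\lambda,\alpha)|\leq C\lambda^n\int_{|\beta-\kappa(\alpha)|\leq\e_0}e^{\lambda\ell(\alpha)-4c_0\lambda|\beta-\kappa(\alpha)|^2}|Tu(4\lambda,\beta)|\,d\beta+Ce^{-\lambda/C}.
\]
By \eqref{eq:weight}, $v$ satisfies \eqref{eq:mean} with $c=2c_0$, $\mu=4$ and $\sigma=1$. Hence it satisfies \eqref{eq:step}.

Along a $\delta$-chain, \eqref{eq:contr} gives
\[
r(\alpha_{j+1})\leq\tfrac13r(\alpha_j)+\delta4^{-j/4},\qquad
|\alpha_{j+1}-\alpha_j|\leq\tfrac43r(\alpha_j)+\delta4^{-j/4}.
\]
A chain starting in $N_0=\{|\alpha-\rho_0|<\delta\}$ therefore has total length $\mathcal O(\delta)$, and for small $\delta$ there are no exit points. By Lemma \ref{l:iter},
\[
|Tu(\lambda,\alpha)|\leq Ce^{\gamma\lambda r(\alpha)^2-\lambda/C},\qquad\alpha\in N_0 .
\]
Since $r(\rho_0)=0$, the right side decays exponentially near $\rho_0$. Thus $\rho_0\notin\WFa(u)$.
\end{proof}

\end{document}
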